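\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\pair}{\mathsf{p}}
\newcommand{\A}{\mathcal{A}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}

\title{Non-linear polynuclear growth and the kinetic limit of the HPP lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the deterministic lattice gas of Hardy, Pomeau and de Pazzis in the Boltzmann--Grad scaling. Its limit is known not to be the discrete Boltzmann equation. We identify it: the rows and columns of the lattice become independent polynuclear growth processes, and the nucleation rate of each family is the annihilation rate of the other. We prove convergence on the whole lifespan of this non-linear system, with no smallness assumption on the time or the data. The lifespan is infinite for data that depend on one coordinate. At equilibrium, the limiting number of particles crossing a bond has Baik--Rains fluctuations of order $t^{1/3}$.
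\end{abstract}

\section{Introduction}

\subsection{Motivation}

The automaton of Hardy, Pomeau and de Pazzis (HPP) \cite{HPP} is the original lattice gas automaton. Particles move on the square lattice with one of four velocities, and two particles that meet head-on leave at right angles. The dynamics is deterministic and reversible. At low density, the hypothesis of molecular chaos predicts that the densities $\rho_1,\dots,\rho_4$ of particles moving right, left, up and down solve the planar Broadwell equation
\begin{equation}\label{eq:broadwell}
(\partial_t\pm\partial_x)\rho_{1,2}=2(\rho_3\rho_4-\rho_1\rho_2),\qquad
(\partial_t\pm\partial_y)\rho_{3,4}=2(\rho_1\rho_2-\rho_3\rho_4).
\end{equation}
For hard spheres, the corresponding prediction was proved for short times by Lanford \cite{Lanford}. Deng, Hani and Ma \cite{DHM} extended it to the lifespan of a regular solution, and their theorem now also covers short-range potentials \cite{OpenAI,DJW}.

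With four velocities the prediction is wrong. Uchiyama \cite{Uchiyama} showed that, for a gas of hard squares, Lanford's series can be controlled for short times but does not converge to the solution of the Broadwell equation. This is still the standard counterexample in the subject \cite{PS26}. De Masi, Esposito and Presutti \cite{DEP} proved that the HPP automaton also converges to an evolution that is not of kinetic type. They recovered \eqref{eq:broadwell}, for as long as its solution is bounded, by adding random stirring to the dynamics.

As far as we know, two questions have remained open for the deterministic automaton. Which closed equation replaces \eqref{eq:broadwell}? Does the limit exist beyond the time of convergence of Lanford's series? We answer both. The objects that become independent are the lines of the lattice, and each line converges to a polynuclear growth (PNG) process, a basic model of the Kardar--Parisi--Zhang class.

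\subsection{The HPP automaton at low density}

Fix $\eps>0$ and let $e_1=-e_2=(1,0)$ and $e_3=-e_4=(0,1)$. A \emph{site} is a point $z=(t,x,y)\in\eps(\Z_+\times\Z^2)$ such that $(t+x+y)/\eps$ is even. (The odd points carry a second copy of the system, which never interacts with the first.) Let $\eta_i(z)\in\{0,1\}$ indicate whether a particle with velocity $e_i$ arrives at $z$. If $\eta(z)$ is one of the two states $(1,1,0,0)$ and $(0,0,1,1)$, it is replaced by the other. Every other state is left unchanged. Each particle then moves with its velocity for a time $\eps$.

The following assumption is in force throughout.

\begin{assumption}
The variables $\eta_i(0,x,y)$ are independent, with mean $2\eps f_i(x,y)$. The functions $f_1,\dots,f_4\colon\R^2\to\R_+$ are continuous and bounded by a constant $F$.
\end{assumption}

A \emph{line} is a row or a column of the lattice, and its particles are those that move along it. A line carries of order one particle per unit length. A collision annihilates a pair of particles on one line and creates a pair on a perpendicular line. We encode the \emph{trajectory} of a line $\ell$ by the marked point measure $\Pi^\eps_\ell$ on $\R_+\times\R$ that records its initial particles with their directions, its creations and its annihilations.

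\subsection{Non-linear polynuclear growth}

Let $f_\pm\colon\R\to\R_+$ and $c\colon[0,T]\times\R\to\R_+$ be bounded and continuous. The \emph{PNG process} with data $(f_+,f_-,c)$ is built from three independent Poisson processes, whose points we call \emph{sources}. At time $0$, particles with velocity $\pm1$ are placed with intensity $f_\pm(x)\,dx$. Pairs of particles with velocities $+1$ and $-1$ are created with intensity $c(t,x)\,dt\,dx$. Two particles that meet annihilate. By Lemma~\ref{lem:formula} below, the annihilation points have a continuous intensity, which we denote by $\A[f_+,f_-,c](t,x)$.

We look for two bounded continuous functions $a_H,a_V\ge0$ on $[0,T]\times\R^2$ such that
\begin{equation}\label{eq:main}
\begin{aligned}
a_H(t,x,y)&=\A\big[f_1(\cdot,y),\,f_2(\cdot,y),\,a_V(\cdot,\cdot,y)\big](t,x),\\
a_V(t,x,y)&=\A\big[f_3(x,\cdot),\,f_4(x,\cdot),\,a_H(\cdot,x,\cdot)\big](t,y).
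\end{aligned}
\end{equation}
A solution attaches to each horizontal or vertical line $\ell$ of the plane the PNG process whose data appear in \eqref{eq:main}. We call it a \emph{non-linear PNG process}, by analogy with the non-linear processes of mean-field theory \cite{Sznitman}, and we write $\Pi_\ell$ for its trajectory.

\begin{proposition}\label{prop:wp}
There is $T^*\in(0,\infty]$ such that \eqref{eq:main} has a unique solution on $[0,T]$ for every $T<T^*$. If $T^*<\infty$, the solution is unbounded on $[0,T^*)\times\R^2$. If the $f_i$ are supported in a square $[0,d]^2$ with $8dF\le1$, then $T^*=\infty$.
\end{proposition}

Here is the intuition behind \eqref{eq:main}. Particles on the same row meet with probability of order one, so their correlations survive in the limit. However, the pairs created on a row come from different columns, each of which contributes with probability of order $\eps$. If the columns are nearly independent, these creations should form a Poisson process whose intensity is the annihilation rate of the columns.

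\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $T<T^*$. For each $\eps$, let $\ell^\eps_1,\dots,\ell^\eps_m$ be distinct lines of the lattice, which converge to lines $\ell_1,\dots,\ell_m$ as $\eps\to0$. Then $(\Pi^\eps_{\ell^\eps_1},\dots,\Pi^\eps_{\ell^\eps_m})$ converges in law, for the vague topology on $[0,T]\times\R$, to a vector of independent non-linear PNG trajectories distributed as $\Pi_{\ell_1},\dots,\Pi_{\ell_m}$.
\end{theorem}

The proof expands the dynamics backward in time around a system of independent lines, and bounds the error by a sum over branching histories. Several of its ingredients come from earlier work. Centred correlations are the $v$-functions of \cite{DEP,DP} and the correlation errors of \cite{PS17}. Time layers with growing cutoffs were used in \cite{BGS}. Following only the non-factorised part through the layers, with polylogarithmic cutoffs, is the strategy of \cite{DHM}. Keeping a collision parameter hidden until it causes a contact is a device that also appears in \cite{OpenAI}.

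Our argument differs from these in two ways. (i) Recollisions within a line contribute at leading order, so we centre whole lines and keep their internal dynamics exact. (ii) On a lattice, one coincidence between lines may force many others at no cost in probability. We therefore do not try to gain a small factor from each recollision. We gain only at the leaves of the tree of lines, and we control the forced collisions by a deterministic inequality (Lemma~\ref{lem:zigzag}).

We give three consequences. Let $\rho_1,\rho_2$ be the mean particle densities of the horizontal non-linear PNG processes, and $\rho_3,\rho_4$ those of the vertical ones. Counting creations and annihilations gives, in the sense of distributions,
\begin{equation}\label{eq:transport}
(\partial_t\pm\partial_x)\rho_{1,2}=a_V-a_H,\qquad(\partial_t\pm\partial_y)\rho_{3,4}=a_H-a_V .
\end{equation}

\begin{corollary}\label{cor:lln}
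Let $t<T^*$, $t_\eps=\eps\lfloor t/\eps\rfloor$ and $\phi\in C_c(\R^2)$. Then, in $L^2$,
\[
\eps\sum_{x,y}\eta_i(t_\eps,x,y)\,\phi(x,y)\longrightarrow\int\rho_i(t,x,y)\,\phi(x,y)\,dx\,dy .
\]
\end{corollary}

\begin{corollary}\label{cor:global}
If the $f_i$ depend only on $x$, then $T^*=\infty$. The convergence therefore holds for all times, whatever the size of the data.
\end{corollary}

\begin{corollary}\label{cor:kpz}
Let $f_i\equiv\rho>0$, and let $Y^\eps_t$ be the number of crossings of the bond between $(0,0)$ and $(\eps,0)$ up to time $t$. As $\eps\to0$ and then $t\to\infty$, the variable $(Y^\eps_t-2\rho t)/(\rho t)^{1/3}$ converges in law to the Baik--Rains distribution $F_0$.
\end{corollary}

We do not know whether $T^*$ can be finite for general two-dimensional data; see \cite{BF} for the same question about \eqref{eq:broadwell}. We also do not treat Uchiyama's hard squares.

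\subsection{Comparison with the Broadwell equation}

Equation \eqref{eq:broadwell} results from closing \eqref{eq:transport} by $a_H=2\rho_1\rho_2$ and $a_V=2\rho_3\rho_4$. Lemma~\ref{lem:formula} provides explicit random variables $\alpha_\pm$ such that $\rho_1=\E[\alpha_+]$, $\rho_2=\E[\alpha_-]$ and
\[
a_H=2\rho_1\rho_2+2\operatorname{Cov}(\alpha_+,\alpha_-).
\]
The error made by molecular chaos is exactly this covariance.

\begin{example}
Let $f=(\rho,\rho,0,0)$ be constant and let $t\to0$. Then $a_V=O(t^2)$. In the notation of Lemma~\ref{lem:formula}, $\alpha_\pm=\rho\ind_{\{\sigma_\pm=0\}}+O(t^3)$ on a row. Each event $\{\sigma_\pm>0\}$ has probability $2\rho t+O(t^2)$. Both occur when the base of the triangle carries two particles that move apart, so their intersection has probability $2\rho^2t^2+O(t^3)$. Hence $a_H-2\rho_1\rho_2=-4\rho^4t^2+O(t^3)$.
\end{example}

\subsection{Outline}

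Section~\ref{S:limit} solves \eqref{eq:main} and introduces its lattice version. Section~\ref{S:expansion} expands the automaton around that version. The main estimates are in Section~\ref{S:counting}, which bounds the histories produced by the expansion. Section~\ref{S:proofs} completes the proofs.

\section{Well-posedness of the limit}\label{S:limit}

\subsection{The annihilation rate}

Consider a PNG process and a point $(t,x)$. The backward triangle with apex $(t,x)$ has sides $\gamma_\pm(s)=x\mp(t-s)$, $0\le s\le t$. Run the process using only the sources strictly between the two sides. Let $\sigma_\pm$ be the last time at which a particle leaves the triangle through $\gamma_\pm$, with $\sigma_\pm=0$ if none does. Set
\[
\alpha_\pm=f_\pm(\gamma_\pm(0))\,\ind_{\{\sigma_\pm=0\}}+\int_{\sigma_\pm}^t c(s,\gamma_\pm(s))\,ds .
\]

\begin{lemma}\label{lem:formula}
The mean density of particles with velocity $\pm1$ at $(t,x)$ is $\E[\alpha_\pm]$, and $\A(t,x)=2\E[\alpha_+\alpha_-]$. These functions are continuous. For two sets of data bounded by $K$ on $[0,T]$,
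\begin{equation}\label{eq:lip}
|\A-\A'|(t,x)\le C(K,T)\Big(\max_\pm\sup|f_\pm-f'_\pm|+\int_0^t\sup|c-c'|(s,\cdot)\,ds\Big),
\end{equation}
where the suprema are taken over the triangle.
\end{lemma}

\begin{proof}
Add a source on $\gamma_+$. Its particle with velocity $+1$ reaches $(t,x)$ if and only if no particle crosses $\gamma_+$ afterwards. The same holds for $\gamma_-$, and sources on the sides do not affect the interior of the triangle. The formulas now follow from the Mecke formula for one and for two sources. The factor $2$ is the Jacobian of $(t,x)\mapsto(x-t,x+t)$.

Almost surely, no source or annihilation lies on the sides of a given triangle. The variables $\alpha_\pm$ are then continuous at its apex, and dominated convergence gives continuity. For \eqref{eq:lip}, couple the interior sources so that they differ with probability at most the $L^1$ distance between their intensities. When they agree, so do the times $\sigma_\pm$.
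\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
Write \eqref{eq:main} as $a=\Lambda a$, and let $\|a(t)\|$ be the supremum of both components at time $t$. By Lemma~\ref{lem:formula}, $\Lambda$ preserves continuity and
\[
\|\Lambda a(t)\|\le2\Big(F+\int_0^t\|a(s)\|\,ds\Big)^2 .
\]
Uniqueness follows from \eqref{eq:lip} and Gr\"onwall's inequality. Suppose that a solution is given on $[0,T_0]$, with $T_0\ge0$ and $\int_0^{T_0}\|a\|\le B$. Put $K=2(F+B+1)^2$. Then $\Lambda$ preserves the set of non-negative continuous extensions to $[0,T_0+1/K]$ that are bounded by $K$, and Picard iteration converges there by \eqref{eq:lip}. This proves the first two statements.

In the last case, $\Lambda$ preserves the set of functions bounded by $8F^2$ and supported in the square. Indeed, $\alpha_\pm\le F+8dF^2\le2F$, and $\alpha_+\alpha_-=0$ outside the square. Picard iteration then converges on every time interval.
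\end{proof}

\subsection{A lattice version of the limit}

Fix $T<T^*$ and $R>T$. The dynamics inside the cone
\[
D=\{(t,x,y):0\le t\le T,\ |x|\vee|y|\le R-t\}
\]
does not depend on the outside, so from now on we work in $D$. Constants $C$ may depend on $f$, $T$ and $R$, and $\eps$ is small.

A \emph{wire} is the straight space-time path that starts at an initial site of $D$ with one of the four velocities. A configuration is a set of occupied wires, and free motion does not change it. The sites of $D$ are called \emph{gates}. A gate lies on one row and one column, and acts on two wires of each. A line has a \emph{pair} at the gate if both of its wires there are occupied. There are at most $C/\eps$ lines, $C/\eps$ wires per line and $C/\eps$ gates per wire. We list the gates in order of non-decreasing time. The configuration of the automaton at \emph{stage} $k$, that is, after $k$ gates, is denoted by $X_k$.

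The \emph{mean-field lines} have the same initial law as the automaton, but evolve independently. Let $z$ be a gate on the lines $\ell$ and $\ell'$, and let $q^\ell_z$ be the probability that the mean-field line $\ell$ has a pair at $z$ just before $z$ acts. If $\ell$ has a pair at $z$, the pair is annihilated. If $\ell$ is empty at $z$, a pair is created with probability $q^{\ell'}_z$. A single particle is unaffected. This defines the system by induction on time.

\begin{proposition}\label{prop:discrete}
Uniformly in $z\in D$, we have $q_z^\ell/(2\eps^2)-a_H(z)\to0$ if $\ell$ is a row, and $q_z^\ell/(2\eps^2)-a_V(z)\to0$ if $\ell$ is a column. If $\ell^\eps\to\ell$, the mean-field trajectory of $\ell^\eps$ converges in law to $\Pi_\ell$ inside the cone.
\end{proposition}

\begin{proof}
First consider one lattice line on which creations are attempted independently, with probabilities $2\eps^2c^\eps(z)$, where $c^\eps$ is bounded. Condition on the sources strictly between the two wires through $z$. These wires are then independent. Each is occupied at $z$ if and only if it carries a source after its last crossing by another particle. (An outgoing initial particle at a corner of the triangle has probability $O(\eps)$.) Hence
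\[
q_z^\ell/(2\eps^2)=2\E[\alpha^\eps_+\alpha^\eps_-]+O(\eps),
\]
where $\alpha^\eps_\pm$ is $\alpha_\pm$ with a Riemann sum in place of the integral. The coupling used for \eqref{eq:lip} gives the same estimate on the lattice, with a sum over times $s<t$ and an error $O(\eps)$.

If $c^\eps$ converges uniformly to a continuous $c$, the sources converge in law to Poisson processes. Almost surely, no two limiting sources lie on a common characteristic. In that situation the lattice rule is the PNG rule, and the annihilation points and exit times depend continuously on the sources. The trajectory therefore converges, and so does $\E[\alpha_+^\eps\alpha_-^\eps]$ along every convergent sequence of gates.

Apply this with $c^\eps=a_V$ on the rows and $c^\eps=a_H$ on the columns, and compare with the mean-field lines. Let $e(t)$ be the largest error in the first statement up to time $t$. As long as $e\le1$ at earlier times, we get $e(t)\le o(1)+C\eps\sum_{s<t}e(s)$. Gr\"onwall's inequality proves the first statement, and the second follows.
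\end{proof}

We can therefore fix $K\ge1$ such that, with $\lambda=K\eps$,
\begin{equation}\label{eq:lambda}
2\eps F\le\lambda\qquad\text{and}\qquad q_z^\ell\le\lambda^2\quad\text{for all }z,\ell .
\end{equation}
This is the only information on the limit that is used in the next two sections.

\section{Expansion around independent lines}\label{S:expansion}

Our goal is the following result, which is proved in Section~\ref{SS:mainproof}.

\begin{proposition}\label{prop:chaos}
Fix $m\ge1$.
\begin{enumerate}
\item[(a)] The total variation distance between the joint trajectory in $D$ of $m$ distinct lines of the automaton and that of the same mean-field lines tends to $0$, uniformly in the choice of the lines.
\item[(b)] For $\eps$ small, $\P(S\subset X_k)\le(C\eps)^{|S|}$ for every stage $k$ and every set $S$ of at most $m$ wires.
\end{enumerate}
\end{proposition}

\subsection{Construction of the expansion}

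Fix a stage $k_0$, a non-empty set of lines called \emph{roots}, and a possibly empty set $S$ of wires of the roots. Let $m$ be $|S|$ plus the number of roots. Let $\Phi$ be a function of the trajectories of the roots up to stage $k_0$, with $|\Phi|\le\ind_{\{S\subset X_{k_0}\}}$. We expand $\E[\Phi]$ by treating the gates $k_0,k_0-1,\dots,1$ in turn.

In each term of the expansion, every line is \emph{idle}, \emph{dormant} or \emph{awake}. Lines that are not idle are \emph{active}. At stage $k$ a term has the form $\E[\Psi(X_k)]$, where $\Psi$ depends only on the active lines. (It also depends on the earlier trajectories of the roots. We omit this variable, since all our bounds are uniform in it.) At the start there is one term, with $\Psi=\Phi$, in which the roots are awake and all other lines are idle.

Let $z$ be the next gate, and let $\ell,\ell'$ be its lines. Write $G_z$ for composition with the HPP rule at $z$, and $M_z^\ell$ for the Markov operator of the mean-field line $\ell$. We must rewrite $G_z\Psi$. If both lines are idle, then $G_z\Psi=\Psi$. There are three other cases.

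\medskip\noindent\emph{Both lines are awake.} We keep $G_z\Psi$, and call $z$ a \emph{true gate}.

\medskip\noindent\emph{The line $\ell$ is active and $\ell'$ is idle.} Let $a,b$ be the states of $\ell,\ell'$ at $z$ before it acts, and write $\pair$ for a pair. The indicator that the HPP rule leaves $\ell$ in the state $a'$ is
\begin{equation}\label{eq:split}
M_z^\ell(a,a')+\ind_{\{a=\varnothing\}}\big(\ind_{\{b=\pair\}}-q_z^{\ell'}\big)\chi(a')+\ind_{\{a=\pair,\,b\ne\varnothing\}}\chi(a'),
\end{equation}
where $\chi(a')=\ind_{\{a'=\pair\}}-\ind_{\{a'=\varnothing\}}$. This gives three terms. In the first, no status changes. The second is an \emph{ordinary spawn}, after which $\ell$ is awake and $\ell'$ is dormant. The third is a \emph{blocked spawn}, after which both lines are awake. In either spawn, $\ell'$ is called a \emph{child} of $\ell$.

\medskip\noindent\emph{Both lines are active and at least one is dormant.} We write
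\[
G_z\Psi=M_z^\ell M_z^{\ell'}\Psi+(G_z-M_z^\ell M_z^{\ell'})\Psi .
\]
In the first term no status changes. The second is a \emph{contact}, after which both lines are awake.

\medskip
Spawns and contacts are called \emph{marks}, and a term is specified by its marks. A term with $n$ spawns has at most $2n$ marks, since every contact wakes a dormant line.

The function $\Psi$ is \emph{centred in each dormant line}: its integral over that line, under the mean-field law at the current stage, vanishes. This holds when the line is spawned, by \eqref{eq:split}. It is preserved afterwards, because only $M^\ell_z$ acts on a line $\ell$ that stays dormant.

We stop the terms that grow too large. Fix $\delta>0$, let $J=\lfloor T/\delta\rfloor+1$, and let \emph{layer} $j\le J$ consist of the gates with time in $[(j-1)\delta,j\delta)$. Put
\[
n_J=\lceil\log(1/\eps)\rceil,\qquad n_j=n_{j+1}^{10}\quad(1\le j<J).
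\]
A term is \emph{stopped}, and is not expanded further, if its number of spawns reaches $n_j$ at a gate of layer $j$. All other terms reach stage $0$, where the lines are independent. Those that still have a dormant line vanish by centring. We call the remaining ones \emph{complete}. Thus $\E[\Phi]$ is exactly the sum of the complete and the stopped terms.

\subsection{Histories and their weights}

Expand the operators of a complete or stopped term into matrix entries. A \emph{history} $H$ consists of such a term and of a configuration of the active lines at each stage, such that the product of the entries is non-zero and the configuration at stage $k_0$ contains $S$. \emph{Until the end of Section~\ref{S:counting}, histories are read backward in time}, and words such as ``first'', ``born'' and ``dies'' refer to this order.

A \emph{particle} is a maximal interval of occupation of a wire. The initial particles on the wires of $S$ are \emph{pinned}, and the other initial particles of the roots are \emph{free}. The \emph{weight} of a move is the absolute value of its entry times $\lambda^\Delta$, where $\Delta$ is the increase in the number of particles on the active lines. By \eqref{eq:lambda} and \eqref{eq:split}, the possible moves are as follows. Upper bounds on their weights are given in brackets, and each free particle costs a further factor $\lambda$.

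\begin{itemize}
\item \emph{Mean-field move on one line.} A pair at the gate dies $[1]$. If the line is empty at the gate, a pair may be \emph{inserted} $[\lambda^2]$. Otherwise nothing happens $[1]$.
\item \emph{True gate} $[1]$. A pair dies and is born on the other line, if that line is empty at the gate. Otherwise nothing changes.
\item \emph{Ordinary spawn.} Either a pair of the parent dies $[1]$, or the parent is empty at the gate and remains so $[\lambda^2]$. A pair may be born on the child at the gate. All other particles of the child are declared free.
\item \emph{Blocked spawn.} Either a pair of the parent survives the gate $[1]$, or a pair is born on the parent $[\lambda^2]$. All particles of the child are free, and at least one is at the gate.
\item \emph{Contact.} If a pair is present, no more pairs are born than die $[1]$. Otherwise nothing dies and at most two pairs are born $[2\lambda^2]$.
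\end{itemize}
For the last bound, note that on a state without pairs $G_z$ is the identity, while $M_z^\ell M_z^{\ell'}$ leaves the state unchanged with probability at least $1-2\lambda^2$.

Let $w(H)$ be the product of the weights of the moves, with a factor $\lambda$ for each free particle of the roots. Let $\xi_H$ be the last configuration of $H$. The powers of $\lambda$ telescope, so a term that ends at stage $k$ satisfies
\begin{equation}\label{eq:term}
|\Psi(\xi)|\le\lambda^{|S|-|\xi|}\sum_{H:\ \xi_H=\xi}w(H),
\end{equation}
where the sum is over the histories of that term.

A move is \emph{spontaneous} if it is an insertion, or a mark at a gate where no active line has a pair. Free particles and spontaneous moves are called \emph{seeds}. Each seed belongs to a line: a spawn is assigned to the parent, and a contact to the row. The list above gives
\begin{equation}\label{eq:weight}
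w(H)\le\lambda^{\#\{\text{free particles}\}}\,(2\lambda^2)^{\#\{\text{spontaneous moves}\}} .
\end{equation}
If $H$ has $n$ spawns and $\kappa$ seeds, its \emph{size} is $N=m+n+\kappa$. Only seeds increase the number of particles, each by at most four. Hence at most $4N$ particles are alive at any stage, and at most $2N$ pairs die in mean-field moves.

\section{Counting the histories}\label{S:counting}

In this section we prove that large histories are negligible, even after an exponential tilt. The constants $C$ do not depend on $\delta$.

\begin{proposition}\label{prop:sum}
For every $\beta\ge1$ there are $\zeta,\tau>0$, independent of $\delta$, such that the following holds for each $\delta$ and all small $\eps$. If $m/\zeta\le n\le n_1$, the sum of $w(H)\beta^{4N}$ over the complete histories with $n$ spawns is at most $2^{-n}$. If $\delta\le\tau$, the same bound holds for the stopped histories.
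\end{proposition}

The idea is as follows. In a complete history, every spawned line without children has been involved in a contact or a blocked spawn. If there are many such leaves, the history contains many coincidences, each of which costs a factor $\eps$. If there are few, only few lines are dormant at any given time. Most lines must then have a child very soon after their activation, which is unlikely as well.

\subsection{An exponential bound}

Number the active lines in order of activation, with the roots first, and let $\kappa_i$ be the number of seeds of the $i$-th line. A line is \emph{$\tau$-quick} if it starts dormant and is woken by spawning a child within time $\tau$ of its activation.

\begin{lemma}\label{lem:cards}
Fix $n$, $\tau\ge\eps$, a number $A_i\ge1$ for each active line, and a set $I$ of indices of spawned lines. Summing over the histories with $n$ spawns in which all lines of $I$ are $\tau$-quick,
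\[
\sum_Hw(H)\prod_iA_i^{\kappa_i}\le C^m\,\tau^{|I|}\prod_ie^{CA_i}.
\]
\end{lemma}

\begin{proof}
The \emph{card} of a line lists the wires of its free particles, and the gates and types of its spontaneous moves. The only other choices in a history are made at gates that are not true gates and where a pair is present. There are at most $CN$ of these, and we record the choices in a word over a fixed finite alphabet. The cards and the word determine $H$.

At the cost of a factor $C^N$, we can give the words weights of total mass at most one. We absorb this factor into the constants and fix the word. The $i$-th line and the gate $z_i$ of its activation are then determined by the cards of the earlier lines. We may therefore sum over the cards from the last to the first.

A line has at most $C/\eps$ wires and $C/\eps^2$ gates. By \eqref{eq:weight}, the sum over its cards is at most
\[
(1+CA_i\lambda)^{C/\eps}(1+CA_i\lambda^2)^{C/\eps^2}\le e^{CA_i}.
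\]
Suppose that the line is $\tau$-quick. Two particles born together at $z_i$ never meet again. So, within time $\tau$ of $z_i$, the card contains a spontaneous move, or a crossing of two free wires, or a crossing of a free wire with one of the two wires through $z_i$. There are $C\tau/\eps^2$ choices of weight $C\lambda^2$ in the first two cases, and $C\tau/\eps$ choices of weight $C\lambda$ in the third. The sum over such cards is thus at most $C\tau A_i^2e^{CA_i}$.
\end{proof}

\subsection{Forced collisions}

An \emph{event} is a spontaneous move, or a move that acts on a pair. It is \emph{real} if it is a mark or takes place at a true gate. A particle \emph{attends} a real event if it is at the gate, on an active line, when the gate is reached. The free particles that a blocked spawn places at its gate are also said to attend it.

Free and inserted particles are called \emph{random}. A real event is \emph{fresh} if it is spontaneous, or if it is the first real event attended by some random particle. A fresh event that is not an ordinary spawn is a \emph{coincidence}. In particular, every blocked spawn is a coincidence.

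A dormant line has seen only mean-field moves since its activation, so every pair on it contains a random particle that has attended no real event. Consequently,
\begin{equation}\label{eq:contact}
\text{a contact that is not fresh has a pair on an awake line, and wakes exactly one line.}
\end{equation}
We use four counts:
\begin{itemize}
\item $g$ is the number of coincidences;
\item $s$ is the number of ordinary spawns that are not fresh;
\item $h$ is the number of lines activated by a fresh ordinary spawn and woken by a contact that is not fresh;
\item $r$ is the number of lines woken by a contact.
\end{itemize}
These definitions give $r\le2g+s+h$.

\begin{lemma}\label{lem:zigzag}
Every history satisfies $s\le6g+|S|$.
\end{lemma}

\begin{proof}
A \emph{block} is a pinned particle, a pair of non-random particles born together at a real event, or a random particle that survives the first real event it attends. In the last case that event is a coincidence, because all attendants of an ordinary spawn die. A coincidence accounts for at most six blocks.

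When a pair dies at a real event that is not fresh, both of its particles belong to blocks. Join these two blocks by an edge. This defines a graph on the blocks of each line, and we claim that it is a forest. A cycle could only use blocks that are pairs, and would use both particles of each. One particle of a pair moves in the positive direction and the other in the negative direction. If the positive particle of a pair $P$ dies with the negative particle of a pair $P'$, then $P$ was born at a strictly smaller coordinate than $P'$. The birth coordinates would thus be strictly monotone around the cycle, which is impossible.

A line that has a block therefore has fewer edges than blocks. Each line carries at most one pair born at an ordinary spawn. So the total number of edges is at most the number of all the other blocks, which is at most $|S|+6g+s'$. Here $s'$ is the number of pairs born at true gates and contacts that are not fresh. Each of these births comes with a death at the same event, and so does each spawn counted by $s$. Hence $s+s'\le|S|+6g+s'$.
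\end{proof}

The lemma gives no bound on $s'$. A polynomial bound will be enough, and it follows from a version of Bony's functional \cite{Bony}.

\begin{lemma}\label{lem:bony}
A history of size $N$ has at most $CN^3$ events.
\end{lemma}

\begin{proof}
All but $CN$ events take place at true gates. Set aside the times of the other events, together with the first and last times of the history. These $CN$ times carry at most $CN$ events each.

Between two consecutive such times, a fixed number of particles, at most $4N$, move freely and undergo HPP collisions. Let $x_i$ and $v_i$ be their abscissae and horizontal velocities, and put
\[
\mathcal B=\sum_{i<j}\operatorname{sgn}(x_i-x_j)(v_i-v_j),\qquad \operatorname{sgn}(0)=0.
\]
Then $|\mathcal B|\le16N^2$. A collision does not change $\mathcal B$, and each summand is non-decreasing under free motion. Just before or just after an event, two particles with different horizontal velocities occupy its gate. Their summand increases by at least $1$ during the adjacent step of free motion. The interval thus contains at most $CN^2$ events.
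\end{proof}

\subsection{The cost of coincidences}

\begin{lemma}\label{lem:code}
For $N\ge2$ and $k\ge0$, the histories of size $N$ with $\max(g,h)\ge k$ have total weight at most $N^{CN}\eps^k$.
\end{lemma}

\begin{proof}
Call an event \emph{automatic} if it takes place at a true gate and is not fresh. At most $CN$ events are not automatic. Number the particles in order of birth. For each non-automatic event, the \emph{pattern} of $H$ records
\begin{itemize}
\item its rank among all events, and its type;
\item the indices of the active lines on which it acts, including a new child;
\item the numbers and directions of the particles that attend it, die in it or are born in it.
\end{itemize}
The pattern also records the total number of events, and the line and direction of each free particle. It contains no positions. By Lemma~\ref{lem:bony}, there are at most $N^{CN}$ patterns.

The \emph{parameters} of $H$ are the starting coordinate of the wire of each random particle, and the time and position along its line of each spontaneous mark. Their number $d$ is at most $2N$, each takes at most $C/\eps$ values, and $w(H)\le2^N\lambda^d$ by \eqref{eq:weight}. It is therefore enough to show that the pattern and the parameters still determine $H$ after we erase $g$ parameters, or alternatively $h$ parameters, selected according to the pattern.

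Each erased parameter will be attached to a fresh event, with at most one per event. It will be either the position of that event, or the wire of a random particle for which this is the first real event.

\medskip\noindent\emph{Reconstruction.} We go through the events in order. Mean-field events need not be located at once, since the pattern says which particles appear and disappear. Their gates are found at the end, as crossings of two known wires. Real events are located in turn, except for some postponed ordinary spawns described below. A line is located when its spawn is.

Consider a non-automatic real event to which no erased parameter is attached. If it is spontaneous, its parameters give its gate. Otherwise its gate is the crossing of the wires of its pair. These are known, since a wire that is erased for a later event belongs to a particle that cannot attend this one.

To locate an automatic event, consider the living particles on located lines that are not random or have already attended a real event. Their wires are known. The event is at the first gate, after the last located real event, where two of them form a pair. Indeed, an earlier such gate would have carried an event, and any event that we have left unlocated kills its pair. No other particles attend an automatic event, so its outcome is determined as well.

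\medskip\noindent\emph{Erasing $g$ parameters.} We erase one parameter for each coincidence, and postpone nothing.

For a blocked spawn, erase the wire of a free particle that it places at the gate. The gate is located as above, and it gives back the wire. For a spontaneous contact, erase its position, which is the intersection of two lines that are already located.

Any other coincidence has a pair at a gate between two located lines. Erase the wire of one random particle for which it is the first real event. The intersection of the two lines gives the place of the event, and the wire of another attendant gives its time. This locates the gate and recovers the erased wire.

\medskip\noindent\emph{Erasing $h$ parameters.} For each line counted by $h$, consider the fresh ordinary spawn that activates it. Erase its position if it is spontaneous. Otherwise, erase the wire of one random particle for which it is the first real event. We postpone locating this spawn.

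This does not hinder the reconstruction. The attendants of the spawn die in it, and until its contact the child undergoes only mean-field events, which are read from the pattern. In particular, every unlocated active line is dormant. By \eqref{eq:contact}, the contact has a pair on an awake line, so its gate can be located. This gives the position of the child. The intersection of the child with its parent is the place of the postponed spawn. Its time is either a retained parameter or is given by the wire of its other attendant. We thus recover the spawn, the erased parameter and the wires of any pair born there, and the reconstruction continues.
\end{proof}

\subsection{Summation}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
We take $\zeta\le1$, so that $m\le n$ and there are at most $2n$ active lines. By the \emph{mass} of a set of histories we mean the sum of $w(H)\beta^{4N}$ over it. Below, $C_\beta$ denotes constants that may depend on $\beta$. We first show that each of four classes has mass at most $8^{-n}$.
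\begin{enumerate}
\item \emph{More than $Bn$ seeds.} Lemma~\ref{lem:cards} with $A_i=2\beta^4$ bounds the mass by $C_\beta^n2^{-Bn}$. We fix $B$ large.
\item \emph{Some set of at most $\theta n$ lines carries at least $n/4$ seeds.} There are at most $4^n$ sets of indices. Take $A_i=\beta^4/\theta$ on the set and $A_i=\beta^4$ elsewhere. The mass is at most $C_\beta^n\theta^{n/4}$. We fix $\theta$ small.
\item \emph{At least $\theta n/2$ lines are $\tau$-quick.} Summing over the set $I$ of these lines, the mass is at most $C_\beta^n\tau^{\theta n/2}$. We fix $\tau$ small.
\item \emph{At most $Bn$ seeds, and $\max(g,h)\ge\zeta n$.} By Lemma~\ref{lem:code}, the mass is at most $\sum_{N\le(B+2)n}(\beta^4N^C)^N\eps^{\zeta n}$. Since $n$ is at most a fixed power of $\log(1/\eps)$, this is at most $8^{-n}$ for any fixed $\zeta>0$ and all small $\eps$.
\end{enumerate}

It remains to choose $\zeta$ so that these classes cover all the histories in the statement. Take a history outside classes 1, 2 and 4. Then $g,h,m\le\zeta n$, and Lemma~\ref{lem:zigzag} gives $s\le7\zeta n$ and $r\le10\zeta n$. For $\zeta\le1/16$, there are at least $n-s-g\ge n/2$ fresh ordinary spawns. Each uses a seed of its parent, and a seed is used at most twice. The lines that are awake at the end therefore carry at least $n/4$ seeds, so there are more than $\theta n$ of them.

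At most $m+g+r\le12\zeta n$ of these lines are roots, come from blocked spawns, or were woken by a contact. The others were woken by spawning a child. Call such a line \emph{slow} if it is not $\tau$-quick. We bound the number of slow lines in the two cases.

If the history is stopped in layer $j$ and $\delta\le\tau$, every slow line was activated before layer $j$ was reached. There are none if $j=J$. Otherwise there are at most $n_{j+1}$, which is at most $\zeta n_j=\zeta n$ for small $\eps$.

If the history is complete, a spawned line without children comes from a blocked spawn or is woken by a contact. There are thus at most $r+g$ such lines. The lines that are dormant at a given stage have disjoint family trees, and each of these trees contains a line without children. So at most $r+g$ lines are dormant at any stage, and the total time spent dormant is at most $(r+g)T$. There are then at most $11\zeta nT/\tau$ slow lines.

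In both cases the history belongs to class 3 as soon as $\zeta(13+11T/\tau)\le\theta/2$.
\end{proof}

\section{Completing the proofs}\label{S:proofs}

\subsection{A bound over one layer}

We return to the forward direction of time. The stopped terms involve the law of the automaton at intermediate stages. We control it by induction on the layers, using a truncated form of Lanford's estimate.

\begin{lemma}\label{lem:lanford}
Let $K_1\ge1$ and $\delta\le1/(64K_1)$. Suppose that, at the beginning of layer $j$, every set $S$ of at most $n_j^9$ wires is occupied with probability at most $(K_1\eps)^{|S|}$. Then, for small $\eps$ and at every stage of layer $j$, every set $S$ of at most $n_j^3$ wires is occupied with probability at most $(6K_1\eps)^{|S|}$.
\end{lemma}

\begin{proof}
Let $p=|S|\ge1$, and suppose that $S$ is occupied. Tag its particles and run the automaton backward. Whenever a tagged particle shares a gate with untagged ones, tag them as its children. Tags are passed through collisions by a fixed rule. We call the tagged particles at the beginning of the layer the \emph{ancestors} of $S$.

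If $n$ particles are added, the ancestors are determined by a plane forest with $p$ roots and $n$ other vertices, together with a time and a direction for each added particle. There are at most $2^{p+2n}(8\delta/\eps)^n$ possibilities. So, if $p+n\le n_j^9$,
\begin{equation}\label{eq:anc}
\P(S\text{ is occupied and has }p+n\text{ ancestors})\le(2K_1\eps)^p\,2^{-n}.
\end{equation}

If $S$ has more than $n_j^9$ ancestors, one of its particles has more than $u=\lfloor n_j^9/(4p)\rfloor$. Consider the first stage at which some particle has more than $u$ ancestors. A gate merges at most four sets of ancestors, so this particle has at most $4u\le n_j^9$. By \eqref{eq:anc} and a union bound over stages and wires, this has probability at most $CK_1\eps^{-4}2^{-u}$. Since $u\ge n_j^6/5$, $p\le n_j^3$ and $n_j\ge\log(1/\eps)$, this is at most $\eps^p$ for small $\eps$. The total is at most $3(2K_1\eps)^p$.
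\end{proof}

\subsection{Proof of the main theorem}\label{SS:mainproof}

\begin{proof}[Proof of Proposition~\ref{prop:chaos}]
\emph{Complete terms.} At stage $0$, a configuration $\xi$ of the active lines has probability at most $\lambda^{|\xi|}$. By \eqref{eq:term}, the complete terms contribute at most $\lambda^{|S|}\sum_Hw(H)$. We use Proposition~\ref{prop:sum} with $\beta=1$ for $n\ge m/\zeta$, and Lemma~\ref{lem:cards} for smaller $n$. This bounds the contribution by $C_1^m\lambda^{|S|}$, where $C_1\ge1$ does not depend on $\delta$.

Now set $K_1=2C_1^2K$ and $\beta=6K_1/K$. Take $\tau$ from Proposition~\ref{prop:sum} for this $\beta$, and fix $\delta=\min(\tau,1/(64K_1))$.

\medskip\noindent\emph{Stopped terms.} Suppose that the conclusion of Lemma~\ref{lem:lanford} holds in layer $i$, and that $m=o(n_i)$. Consider the terms stopped in that layer. A configuration $\xi$ of the active lines with $|\xi|\le n_i^3$ has probability at most $(\beta\lambda)^{|\xi|}$. Since $|\xi_H|\le4N$, \eqref{eq:term} and Proposition~\ref{prop:sum} show that these configurations contribute at most $2^{-n_i}\lambda^{|S|}$.

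For each term, the active lines carry more than $u=n_i^3$ particles with probability at most
\[
\binom{Cn_i/\eps}{u}(6K_1\eps)^u\le2^{-u}.
\]
A term has at most $2n_i$ marks, each chosen in at most $C\eps^{-3}$ ways, and each mark at most doubles $\|\Psi\|_\infty$. The large configurations thus contribute at most $\eps^{-7n_i}2^{-n_i^3}\le\eps\lambda^{|S|}$. Altogether, the terms stopped in layer $i$ contribute $o(1)\lambda^{|S|}$.

\medskip\noindent\emph{Induction on the layers.} The hypothesis of Lemma~\ref{lem:lanford} holds for $j=1$. Suppose that it holds for the layers $1,\dots,j$, where $j<J$, so that the conclusion holds there too. Let $k_0$ be the end of layer $j$ and let $1\le|S|\le n_{j+1}^9$. Take $\Phi=\ind_{\{S\subset X_{k_0}\}}$, with the lines that meet $S$ as roots. Then $m\le2|S|=o(n_j)$, and the two previous steps give
\[
\P(S\subset X_{k_0})\le\big(C_1^{2|S|}+o(1)\big)\lambda^{|S|}\le(K_1\eps)^{|S|}.
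\]
This is the hypothesis for layer $j+1$, with the same constant. The conclusion of Lemma~\ref{lem:lanford} therefore holds in every layer, which proves (b).

\medskip\noindent\emph{Proof of (a).} Let $S=\varnothing$, let $k_0$ be the last stage, and let $\Phi$ be any function of the trajectories of the $m$ roots with $|\Phi|\le1$. The stopped terms are $o(1)$.

Consider a complete history with $n\ge1$. Its last spawned line has no children, so $r+g\ge1$. Since $r\le2g+s+h$ and $s\le6g$, we get $\max(g,h)\ge1$. Fix $n_0$ large and then $N_0$ larger. The complete histories with $n>n_0$ have total weight at most $2^{-n_0}$, by Proposition~\ref{prop:sum}. Those with $n\le n_0$ and $N>N_0$ have total weight at most $C^{m+n_0}2^{-N_0}$, by Lemma~\ref{lem:cards}. The remaining ones with $n\ge1$ have total weight at most $N_0^{CN_0}\eps$, by Lemma~\ref{lem:code}. So all the terms that contain a spawn contribute $o(1)$, uniformly in $\Phi$ and in the roots.

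In the term without spawns, the roots follow the HPP rule at the gates they share, and the mean-field rule elsewhere. We can couple them with independent mean-field lines until one of the latter has a pair just before or just after a shared gate. There are at most $Cm^2/\eps$ shared gates, so by \eqref{eq:lambda} the coupling fails with probability $O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:chaos}(a) and~\ref{prop:discrete} give the convergence inside the cone $D$, and $R$ is arbitrary.
\end{proof}

\subsection{Limit of the densities}

\begin{proof}[Proof of Corollary~\ref{cor:lln}]
By symmetry, take $i\in\{1,2\}$. The sum is $\eps\sum_yZ_y$, where $Z_y$ is the contribution of row $y$. By Proposition~\ref{prop:chaos}(b), the $Z_y$ are bounded in $L^4$. Each is a function of the trajectory of its row, and this function is almost surely continuous at the limit. Apply Theorem~\ref{thm:main}, with $T\in(t,T^*)$, along convergent sequences of rows. It shows that $\E[Z_y]-\int\rho_i(t,x,y)\phi(x,y)\,dx\to0$ and $\operatorname{Cov}(Z_y,Z_{y'})\to0$, uniformly in $y\ne y'$. The result follows.
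\end{proof}

\subsection{Global existence for one-dimensional data}

We adapt the argument of Crandall and Tartar for the one-dimensional Broadwell model \cite{Tartar}. The estimate that prevents concentration of mass comes here from the automaton itself.

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Suppose that $T^*<\infty$. By uniqueness, the solution does not depend on $y$.

Let $I$ be an interval of length $d\le1$, and let $Z$ be the number of particles in $I\times[0,1]$ at a time $t<T^*$. It depends only on the initial data in a box of bounded size. There, the initial law has density at most $e^{C/\eps}$ with respect to the product Bernoulli measure of parameter $2\eps F$. That measure is invariant, so a binomial tail bound gives, for small $\eps$,
\[
\P\big(Z\ge1/(5\eps)\big)\le e^{C/\eps}(Cd)^{1/(5\eps)},
\]
where $C$ depends only on $F$ and $T^*$. Fix $d$ so small that this tends to $0$. By Corollary~\ref{cor:lln}, $\int_I\sum_i\rho_i(t,x)\,dx\le1/4$ for all such $I$ and all $t<T^*$.

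Let $t_0=\max(T^*-d,0)$ and $t\in[t_0,T^*)$. Equation \eqref{eq:transport} gives
\[
\partial_t(\rho_1+\rho_3)+\partial_x\rho_1=0,\qquad\partial_t(\rho_2+\rho_3)-\partial_x\rho_2=0.
\]
Integrate these over the left and right halves, respectively, of the triangle with apex $(t,x)$ and base at time $t_0$. We obtain
\[
\int_{t_0}^t\rho_1(s,x)\,ds\le\frac14,\qquad\int_{t_0}^t\rho_3(s,x+t-s)\,ds\le\frac14 .
\]
Define
\[
U(t)=F+\sup_{t'\le t,\,x}\int_0^{t'}a_H(s,x)\,ds,\qquad V(t)=F+\sup_{t'\le t,\,x}\int_0^{t'}a_V(s,x+t'-s)\,ds .
\]
Lemma~\ref{lem:formula} gives $a_H\le2\rho_1V$ and $a_V\le2\rho_3U$. Hence $U(t)\le U(t_0)+V(t)/2$ and $V(t)\le V(t_0)+U(t)/2$, so $U$ is bounded on $[0,T^*)$. Then $a_V\le2U^2$ and $a_H\le2(F+T^*\sup a_V)^2$ are bounded too, which contradicts Proposition~\ref{prop:wp}.
\end{proof}

\subsection{Fluctuations at equilibrium}

\begin{proof}[Proof of Corollary~\ref{cor:kpz}]
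We use two known facts about the PNG process with $f_\pm\equiv1$ and $c\equiv2$. First, it is stationary \cite[Section~2]{PrSp}. Second, let $Y_t$ be the number of particles that cross the origin up to time $t$, which is the increment of the PNG height there. Then $(Y_t-2t)/t^{1/3}$ converges in law to $F_0$; see \cite{BR} and \cite[Section~3]{PrSp}.

By scaling, the process with $f_\pm\equiv\rho$ and $c\equiv2\rho^2$ is stationary, so its annihilation rate equals its creation rate. Thus $a_H=a_V=2\rho^2$ solves \eqref{eq:main} for all times. The number of crossings is an almost surely continuous function of the trajectory. By Theorem~\ref{thm:main}, $Y_t^\eps$ converges in law to $Y_{\rho t}$, and the second fact concludes the proof.
\end{proof}

\end{document}
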